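\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\par\smallskip\noindent{\bf Proof.} }
\newcommand{\qed}{\penalty 500\hfill$\square$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1} }

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{Regular and singular extremal solutions for Liouville-type systems with general nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note is concerned with the dimensions in which the system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
-\Delta u&=\mu\, g(v)&\qquad\text{in $\Omega$,}\\
-\Delta v&=\lambda f(u)&\qquad\text{in $\Omega$,}\\
u&=v=0&\qquad\text{on $\partial\Omega$}
\end{aligned}
\right.
\end{equation}
has bounded extremal solutions. Here $\Omega\subset\R^N$ is a smooth bounded domain, $\lambda,\mu>0$, and
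\begin{equation}\label{R}
f,g\in C^2([0,\infty))\ \text{ are positive, strictly increasing, convex and superlinear at infinity.}
\end{equation}
By the work of M.~Montenegro \cite{mon}, the parameters for which \eqref{sys} is classically solvable are delimited by a curve $\Upsilon$. If $(\lambda^*,\mu^*)\in\Upsilon$ and $(\lambda,\mu)=\kappa(\lambda^*,\mu^*)$, there is a minimal classical solution $(u_\kappa,v_\kappa)$ for $0<\kappa<1$, and there is no classical solution for $\kappa>1$. The increasing limit $(u^*,v^*)$ of $(u_\kappa,v_\kappa)$ as $\kappa\uparrow1$ is the extremal solution. When it is bounded, it is classical, and it is smooth if $f$ and $g$ are.

For the Liouville system, $f(s)=g(s)=e^s$, L.~Dupaigne, A.~Farina and B.~Sirakov \cite{dfs} proved boundedness for $N\le9$. For the single equation $-\Delta u=\lambda f(u)$, X.~Cabr\'e, A.~Figalli, X.~Ros-Oton and J.~Serra \cite{cfrs} proved boundedness for $N\le 9$ and every $f$ as in \eqref{R}. One would therefore expect the same range for \eqref{sys}. We show that this is true for any two nonlinearities of regular growth, but that in the full class \eqref{R} the optimal range is $N\le4$. Write
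$$
F(s)=1+\int_0^sf,\qquad G(s)=1+\int_0^sg .
$$

\begin{thm}\label{th1} Assume \eqref{R}.
\begin{enumerate}
\item[(i)] If $1\le N\le4$, all extremal solutions of \eqref{sys} are bounded.
\item[(ii)] The same holds for $1\le N\le9$, provided the two limits
\begin{equation}\label{lim}
\alpha=\lim_{s\to\infty}\frac{F(s)f'(s)}{f(s)^2},\qquad
\beta=\lim_{s\to\infty}\frac{G(s)g'(s)}{g(s)^2}
\end{equation}
exist. If moreover $(\alpha,\beta)\ne(1,1)$, it also holds for $N=10$.
\end{enumerate}
\end{thm}

\begin{thm}\label{th2} Let $N\ge5$ and let $\Omega$ be the unit ball. There exist smooth log-convex functions $f,g$ satisfying \eqref{R} such that $(1,1)\in\Upsilon$ and both components of the corresponding extremal solution are unbounded.
\end{thm}

Thus the dimension in (i) is optimal, and \eqref{lim} cannot be dropped from (ii) for any $N\ge5$. The dimension $9$ in (ii) is optimal too, as shown by $f(s)=g(s)=e^s$ and $\lambda=\mu$ in a ball \cite{jl}.

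\begin{rem}
If the limit $\ell=\lim ff''/f'^2$ of M.~Crandall and P.~Rabinowitz \cite{cr} exists, then $\alpha=1/(2-\ell)$ by l'H\^opital's rule. So in (ii) one may choose $f$ and $g$ independently among $e^s$, $e^{s^2}$, $e^{e^s}$, $(1+s)^p$ with $p>1$, $(1+s)\log(2+s)$, and so on. The quotient in \eqref{lim} was used for the single equation in \cite{agh}.
\end{rem}

\begin{rem}
The closest earlier result is due to A.~Aghajani and C.~Cowan \cite{ac}. They take $f=g$ and assume that the lower and upper limits $\ell_\pm$ of $ff''/f'^2$ satisfy $0<\ell_-\le\ell_+<2$. They obtain boundedness in a range of dimensions depending on $\ell_\pm$, which contains $N\le4$, and contains $N\le9$ if $\ell_-=\ell_+$. Pairs of powers were treated by C.~Cowan \cite{cow2} and H.~Hajlaoui \cite{haj}. These proofs rely on a pointwise comparison between $u$ and $v$, which is not needed here. For the Liouville system, see also \cite{cow1,dg}. We do not settle the case where $5\le N\le9$, $\lambda\ne\mu$, and $f=g$ satisfies only \eqref{R}.
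\end{rem}

We begin with a normalization. Replace $f,g$ by $\lambda^*f,\mu^*g$, which affects neither \eqref{R} nor \eqref{lim}. Let $1/2\le\kappa<\kappa'<1$, $\varphi=u_{\kappa'}-u_\kappa$ and $\psi=v_{\kappa'}-v_\kappa$. By convexity, $-\Delta\varphi>\kappa g'(v_\kappa)\psi\ge0$ and $-\Delta\psi>\kappa f'(u_\kappa)\varphi\ge0$. A dilation of the domain by the factor $\sqrt\kappa$ removes $\kappa$ from the equations. To prove Theorem \ref{th1}, it is thus enough to bound the solutions $(u,v)\in C^2(\overline\Omega)^2$ of \eqref{sys} with $\lambda=\mu=1$ that are \emph{stable}, in the following sense: there are $\varphi,\psi\in C^2(\overline\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, such that
\begin{equation}\label{stab}
-\Delta\varphi\ge P\psi,\qquad-\Delta\psi\ge Q\varphi,\qquad\text{where } P=g'(v),\quad Q=f'(u).
\end{equation}
Until the end of the proof of Theorem \ref{th1}, $(u,v)$ is such a solution. The constants $c,C>0$ do not depend on $(u,v)$. They depend on the domain only through linear estimates, which are uniform under the above dilations. Integrals are over $\Omega$ unless otherwise indicated.

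Let $\delta$ be the distance to $\partial\Omega$, and let $T$ be the inverse of $-\Delta$ with Dirichlet conditions. For bounded $h\ge0$,
\begin{equation}\label{hopf}
Th\ge c\,\delta\int h\delta\qquad\text{and}\qquad\int Th\le C\int h\delta .
\end{equation}
The first inequality is \cite[Lemma 3.2]{bc}, and the second follows from $T1\le C\delta$.

\begin{lem}\label{lstab} For all $h\in C(\overline\Omega)$ and $\xi\in H^1_0(\Omega)$,
\begin{gather}
\int Q\,\big(T(Ph)\big)^2\le\int Ph^2,\qquad\int P\,\big(T(Qh)\big)^2\le\int Qh^2,\label{schur}\\
\int\sqrt{PQ}\,\xi^2\le\int|\nabla\xi|^2.\label{sqrt}
\end{gather}
\end{lem}

\proof
We use Schur's test. By \eqref{stab}, $T(P\psi)\le\varphi$ and $T(Q\varphi)\le\psi$. Since $T$ has a positive symmetric kernel, $(T(Ph))^2\le T(P\psi)\,T(Ph^2/\psi)$, and so
$$
\int Q\,\big(T(Ph)\big)^2\le\int Q\varphi\;T\Big(\frac{Ph^2}{\psi}\Big)=\int\frac{Ph^2}\psi\,T(Q\varphi)\le\int Ph^2 .
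$$
The other half of \eqref{schur} is symmetric. Inequality \eqref{sqrt} comes from \cite{dfs,cg}. To obtain it for $\xi\in C^1_c(\Omega)$, add the inequalities $\int(-\Delta w/w)\xi^2\le\int|\nabla\xi|^2$ for $w=\varphi$ and $w=\psi$, and note that $P\psi/\varphi+Q\varphi/\psi\ge2\sqrt{PQ}$. The general case follows by density.
\qed

The next lemma is a counterpart for systems of G.~Nedev's estimate \cite{ned}, which is obtained by testing stability with the nonlinearity itself. It uses \eqref{schur} rather than \eqref{sqrt}. Set
$$
a=g(v)-g(0)+u,\qquad b=f(u)-f(0)+v,\qquad\hat a=T(Pb),\qquad\hat b=T(Qa).
$$
These functions are nonnegative and vanish on $\partial\Omega$. Let $C_0=\max\{g(f(0)+1),f(g(0)+1)\}$. A direct computation gives
\begin{equation}\label{ab}
-\Delta a=Pb-\sigma+C_0,\qquad-\Delta b=Qa-\tau+C_0,
\end{equation}
where
\begin{align*}
\sigma&=g''(v)|\nabla v|^2+P\,(v-f(0))-g(v)+C_0,\\
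\tau&=f''(u)|\nabla u|^2+Q\,(u-g(0))-f(u)+C_0 .
\end{align*}
By convexity, $C_0\ge g(v)+P\,(f(0)+1-v)$, and likewise with $f$ and $g$ exchanged. Hence
\begin{equation}\label{sigma}
\sigma\ge g''(v)|\nabla v|^2+P\ge0,\qquad\tau\ge f''(u)|\nabla u|^2+Q\ge0 .
\end{equation}
Applying $T$ to \eqref{ab}, we also find
\begin{equation}\label{dom}
a+T\sigma\le\hat a+C\delta,\qquad b+T\tau\le\hat b+C\delta .
\end{equation}

\begin{lem}\label{lL1} Let $N\ge1$ and assume \eqref{R}. Then
\begin{equation}\label{L1}
\int(Pb+Qa)+\int\sigma\,(1+\hat b)+\int\tau\,(1+\hat a)\le C .
\end{equation}
In particular, $f(u)$ and $g(v)$ are bounded in $L^r(\Omega)$ for every finite $r\ge1$ with $(N-2)r<N$.
\end{lem}

\proof
We first prove estimates with the weight $\delta$. Multiply the equations \eqref{ab} by $\psi$ and $\varphi$ respectively, integrate by parts and use \eqref{stab}:
$$
\int Qa\varphi\le\int(Pb-\sigma+C_0)\psi,\qquad\int Pb\psi\le\int(Qa-\tau+C_0)\varphi .
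$$
The sum of these inequalities is
\begin{equation}\label{pair}
\int(\sigma\psi+\tau\varphi)\le C_0\int(\varphi+\psi).
\end{equation}
By \eqref{hopf}, $\varphi\ge c\delta\int\varphi$ and $\psi\ge c\delta\int\psi$. Moreover $u\ge g(0)\,T1\ge c\delta$ and $f'>0$ on $(0,\infty)$, so that $\int Q\delta^2\ge c$ and
$$
\psi\ge T(Q\varphi)\ge c\,\delta\int Q\varphi\delta\ge c\,\delta\int\varphi .
$$
In the same way, $\varphi\ge c\delta\int\psi$. Both $\varphi$ and $\psi$ are therefore at least $c\delta\int(\varphi+\psi)$, and \eqref{pair} yields
\begin{equation}\label{weighted}
\int(\sigma+\tau)\,\delta\le C .
\end{equation}
Let $(\lambda_1,e_1)$ be the first Dirichlet eigenpair of $-\Delta$, with $c\delta\le e_1\le C\delta$. By superlinearity,
$$
\int\big(f(u)+g(v)\big)e_1=\lambda_1\int(u+v)e_1\le\frac12\int\big(f(u)+g(v)\big)e_1+C,
$$
whence $\int(a+b)e_1\le C$. Testing \eqref{ab} with $e_1$ and using \eqref{weighted}, we get $\int(Pb+Qa)\delta\le C$. So, by \eqref{hopf},
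\begin{equation}\label{hats}
\int(\hat a+\hat b)\le C .
\end{equation}

We now remove the weight. By \eqref{schur}, $\int Q\hat a^2\le\int Pb^2$ and $\int P\hat b^2\le\int Qa^2$. Since $\hat a-a=T(\sigma-C_0)$ and $\hat b-b=T(\tau-C_0)$, it follows that
\begin{align*}
0\ge\int Q(\hat a^2-a^2)+\int P(\hat b^2-b^2)&\ge2\int Qa\,(\hat a-a)+2\int Pb\,(\hat b-b)\\
&=2\int(\sigma-C_0)\,\hat b+2\int(\tau-C_0)\,\hat a .
\end{align*}
With \eqref{hats}, this gives $\int(\sigma\hat b+\tau\hat a)\le C$. Next, \eqref{sigma}, \eqref{dom} and \eqref{weighted} imply $\int Pb\le\int\sigma(\hat b+C\delta)\le C$. The outer normal derivative of $a$ is nonpositive, so integrating \eqref{ab} we obtain $\int\sigma\le\int Pb+C_0|\Omega|\le C$. The integrals of $Qa$ and $\tau$ are bounded in the same way, and \eqref{L1} is proved. The last assertion follows from \eqref{dom}, because $T$ maps $L^1$ boundedly into $L^r$.
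\qed

Suppose now that the limits \eqref{lim} exist. We have $f^2-f(0)^2\le2f'F$ by convexity, while $F/f$ is positive and has derivative $1-Ff'/f^2$. Hence $\alpha\in[1/2,1]$, and similarly $\beta\in[1/2,1]$. By l'H\^opital's rule, $\log f/\log F\to\alpha$. Also, $F(s)\le1+sf(s)$ and $s\le Cf(s)$. So, for every $\eps>0$,
\begin{equation}\label{growth}
cF^{1/2}\le f\le C_\eps F^{\alpha+\eps},\qquad cG^{1/2}\le g\le C_\eps G^{\beta+\eps}\qquad\text{on }[0,\infty).
\end{equation}
In particular, by Lemma \ref{lL1},
\begin{equation}\label{half}
\int\big(F(u)^{1/2}+G(v)^{1/2}\big)\le C .
\end{equation}
To improve the exponent, we multiply two H\"older inequalities, as in \cite{dfs}. The test functions are equal powers of the two primitives.

\begin{lem}\label{lz} Let $N\ge3$ and assume \eqref{R} and \eqref{lim}. If $z\ge1$ satisfies
\begin{equation}\label{z}
z^4<16\,\alpha\beta\,(z-1+\alpha)(z-1+\beta),
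\end{equation}
then $F(u)$ and $G(v)$ are bounded in $L^{zN/(N-2)}(\Omega)$.
\end{lem}

\proof
By Sobolev's inequality, it suffices to bound
$$
X=\int\big|\nabla\big(F(u)^{z/2}-1\big)\big|^2\quad\text{and}\quad Y=\int\big|\nabla\big(G(v)^{z/2}-1\big)\big|^2 .
$$
Let $H_1(s)=\frac{z^2}4\int_0^sF^{z-2}f^2$ and $H_2(s)=\frac{z^2}4\int_0^sG^{z-2}g^2$. The equations give $X=\int g(v)H_1(u)$ and $Y=\int f(u)H_2(v)$. By l'H\^opital's rule, at infinity,
$$
\frac{H_1}{fF^{z-1}}\to\frac{z^2}{4(z-1+\alpha)},\qquad\frac{H_2}{gG^{z-1}}\to\frac{z^2}{4(z-1+\beta)} .
$$
In view of \eqref{z}, we can fix $c_1,c_2$ larger than these two limits respectively, and $0<c_0<\sqrt{\alpha\beta}$, such that $c_1c_2<c_0^2$. Below, $f,F$ are evaluated at $u$ and $g,G$ at $v$. If $K$ is large enough, then on $S=\{u>K,\ v>K\}$ we have $H_1(u)\le c_1fF^{z-1}$, $H_2(v)\le c_2gG^{z-1}$ and
$$
\sqrt{PQ}\,(F^{z/2}-1)^2\ge c_0\,\omega F^z,\qquad\sqrt{PQ}\,(G^{z/2}-1)^2\ge c_0\,\omega G^z,\qquad\text{where }\omega=\frac{fg}{\sqrt{FG}} .
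$$
By \eqref{sqrt}, $c_0\int_S\omega F^z\le X$ and $c_0\int_S\omega G^z\le Y$. H\"older's inequality then gives
$$
\int_Sg(v)H_1(u)\le c_1\int_S\omega F^{z-\frac12}G^{\frac12}\le\frac{c_1}{c_0}X^{1-\frac1{2z}}Y^{\frac1{2z}} .
$$
Outside $S$, we have $g(v)H_1(u)\le H_1(K)g(v)+g(K)H_1(u)$. The first term is bounded in $L^1$ by Lemma \ref{lL1}. As for the second, \eqref{growth} and $\alpha\le1$ show that $H_1=o(F^{z+1/N})$ at infinity, while by \eqref{half} and Sobolev's inequality,
$$
\int F^{z+\frac1N}\le\Big(\int F^{\frac{zN}{N-2}}\Big)^{\frac{N-2}N}\Big(\int F^{\frac12}\Big)^{\frac2N}\le C(1+X).
$$
Hence $\int_{\Omega\setminus S}g(v)H_1(u)\le\eta X+C_\eta$ for every $\eta>0$. Treating $Y$ in the same way, we arrive at
\begin{equation}\label{XY}
(1-\eta)X\le\frac{c_1}{c_0}X^{1-\frac1{2z}}Y^{\frac1{2z}}+C_\eta,\qquad
(1-\eta)Y\le\frac{c_2}{c_0}Y^{1-\frac1{2z}}X^{\frac1{2z}}+C_\eta .
\end{equation}
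Fix $\eta<1/2$ with $(1-2\eta)^2>c_1c_2/c_0^2$. If $X$ and $Y$ both exceeded $C_\eta/\eta$, we could absorb $C_\eta$ in each inequality and multiply, obtaining $(1-2\eta)^2\le c_1c_2/c_0^2$. So one of $X,Y$ is at most $C_\eta/\eta$, and \eqref{XY} then bounds the other.
\qed

We are ready for the proof of Theorem \ref{th1}. Since $u=Tg(v)$ and $v=Tf(u)$, it is enough to bound one of the two components.

\step{Step 1. Case $N\le3$.}
Lemma \ref{lL1} bounds $g(v)$ in $L^2(\Omega)$. As $2>N/2$, $u$ is bounded.

\step{Step 2. Case $N=4$.}
The exponent $N/2$ is now just out of reach of Lemma \ref{lL1}. We shall instead bound a truncation of $g(v)$ in $W^{2,1}$. Let $W=1+\hat b$. This function is superharmonic, and $f(u)+T\tau\le CW$ by \eqref{dom}. The Green function $\Gamma$ of $\Omega$ satisfies
\begin{equation}\label{green}
\Gamma(x,y)\le C\min\Big\{\frac1{|x-y|^2},\frac{\delta(x)}{|x-y|^3}\Big\},\qquad
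\Gamma(x,y)\ge\frac c{|x-y|^2}\quad\text{if }|x-y|\le\frac{\delta(x)}2 .
\end{equation}
See \cite{gw} for the upper bound. The lower bound follows by comparison with the Green function of $B_{\delta(x)}(x)$. Since $\int Qa\le C$ and $\int_{B_r(x)}|y-y'|^{-2}dy\le Cr^2$ for all $y'$, we have
\begin{equation}\label{morrey}
\int_{\Omega\cap B_r(x)}W\le Cr^2\qquad\text{for all }x\in\Omega,\ r>0 .
\end{equation}
Fix $x\in\Omega$, and let $\rho=\delta(x)/2$ and $B_\rho=B_\rho(x)$. By \eqref{green},
$$
v(x)\le C\int_{B_\rho}\frac{W(y)}{|x-y|^2}\,dy+C\rho\int_{\Omega\setminus B_\rho}\frac{W(y)}{|x-y|^3}\,dy .
$$
The first term is at most $C\rho^2W(x)$, by the mean value inequality on spheres. The second is bounded, by \eqref{morrey} applied on dyadic annuli. Thus, for some constant $C_1$,
\begin{equation}\label{vW}
v\le C_1(1+\delta^2W)\qquad\text{in }\Omega .
\end{equation}

Next, we estimate $D^2v(x)$. In the sense of distributions,
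$$
\Delta^2v=-\Delta\big(f(u)\big)=Qg(v)-f''(u)|\nabla u|^2=:\nu .
$$
The function $\nu$ is continuous, and $|\nu|\le Qa+C\tau$ by \eqref{sigma}. So $\int|\nu|\le C$ and $T|\nu|\le CW$. Define
$$
v_1(y)=\frac1{8\pi^2}\int_{B_\rho}\log\frac\rho{|y-y'|}\;\nu(y')\,dy' .
$$
Then $\rho^{-4}\int_{B_\rho}|v_1|\le C\int|\nu|\le C$ and, by the lower bound in \eqref{green},
$$
|D^2v_1(x)|\le C\int_{B_\rho}\frac{|\nu(y)|}{|x-y|^2}\,dy\le C\,T|\nu|(x)\le CW(x).
$$
The difference $v-v_1$ is biharmonic in $B_\rho$, and $v$ is positive and superharmonic. Therefore
$$
|D^2(v-v_1)(x)|\le C\rho^{-6}\int_{B_\rho}|v-v_1|\le C\rho^{-2}\big(v(x)+1\big).
$$
Together with \eqref{vW}, this shows that $|D^2v|\le C(W+\delta^{-2})$ in $\Omega$. Put $K=2C_1$. Where $v>K$, \eqref{vW} forces $\delta^{-2}\le W$. Hence
\begin{equation}\label{hess}
|D^2v|\le CW\qquad\text{on }\{v>K\}.
\end{equation}

Now let $w=\int_0^v(g'(s)-g'(K))^+ds$. This is a $C^{1,1}$ function with compact support in $\Omega$, and we extend it by zero. By \eqref{hess} and \eqref{sigma}, almost everywhere,
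$$
|D^2w|\le\big(P|D^2v|+g''(v)|\nabla v|^2\big)\mathbf 1_{\{v>K\}}\le C\sigma W .
$$
So $\int|D^2w|\le C$, by \eqref{L1}. In polar coordinates about any $x\in\Omega$, two integrations by parts give
$$
\int_{\R^4}\frac{w(y)}{|x-y|^2}\,dy=\int_{S^3}\int_0^\infty w\,r\,dr=\frac16\int_{S^3}\int_0^\infty w_{rr}\,r^3\,dr\le\frac16\int|D^2w|\le C .
$$
Finally, $g(v)\le w+g(K)+g'(K)v$, so that $g(v)\le2w+C$ by superlinearity. By \eqref{green}, $u=Tg(v)\le C$. This proves (i).

\step{Step 3. Case $5\le N\le10$.}
Assume \eqref{lim} and let $d=\alpha+\beta-1\in[0,1]$. We claim that $(u,v)$ is bounded as soon as
\begin{equation}\label{m}
\int\big(F(u)^m+G(v)^m\big)\le C\qquad\text{for some }m>Nd/2 .
\end{equation}
Indeed, choose $r>N/2$ and $\eps>0$ with $m/r>d+2\eps$. By symmetry, we may suppose that $M:=F(\|u\|_\infty)\ge G(\|v\|_\infty)$. By \eqref{growth} and \eqref{m},
$$
\|u\|_\infty\le C\|g(v)\|_{L^r}\le CM^{(\beta+\eps-m/r)^+}.
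$$
If the exponent vanishes, the claim is proved. If not,
$$
M\le1+\|u\|_\infty\,f(\|u\|_\infty)\le1+CM^{1+d+2\eps-m/r}.
$$
The last exponent is less than $1$, so $M\le C$ and the claim follows.

If $d=0$, \eqref{m} is given by \eqref{half}. If $d>0$, it is given by Lemma \ref{lz}, provided some $z\ge1$ satisfies \eqref{z} and
\begin{equation}\label{range}
N<2+\frac{2z}d .
\end{equation}
(For two powers, these are the conditions found in \cite{haj}.) When $d=1$, that is $\alpha=\beta=1$, \eqref{z} reads $z<4$, and \eqref{range} can be achieved for $N\le9$. When $0<d<1$, we check that $z=\max\{1,4d\}$ satisfies \eqref{z}. If $d\le1/4$, this amounts to $\alpha\beta>1/4$, which is true. If $1/4<d<1$, note that $(1-\alpha)(1-\beta)\ge0$ implies $\alpha\beta\ge d$ and $(z-1+\alpha)(z-1+\beta)\ge z(z-1+d)$. The right-hand side of \eqref{z} is then at least
$$
64d^2(5d-1)=(4d)^4+64d^2(4d-1)(1-d)>(4d)^4 .
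$$
As \eqref{z} is a strict inequality, it also holds for some $z>\max\{1,4d\}$, and then \eqref{range} holds for $N\le10$. This proves (ii).
\qed

We turn to the proof of Theorem \ref{th2}. As S.~Villegas did for the single equation \cite{vil}, we prescribe a radial solution and read the nonlinearities from it. What is specific to the system is that the two components can grow in turn, on alternating annuli, in such a way that $|x|^4f'(u)g'(v)$ remains small. We use the variable $t=\log(1/|x|)\in[0,\infty)$. On radial functions,
\begin{equation}\label{lap}
-\Delta=e^{2t}\big((N-2)\partial_t-\partial_t^2\big).
\end{equation}

\step{Step 1. Construction of $f$ and $g$.}
Let $\eps=1/(8N^2)$. For $L$ large, there is a smooth nondecreasing function $\chi$ on $\R$, equal to $\eps$ on $(-\infty,0]$ and to $2$ on $[L,\infty)$, such that
$$
|(\log\chi)'|\le\tfrac1{10},\qquad|(\log\chi)''|\le\tfrac1{10}.
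$$
Call a \emph{bump} a profile that rises from $\eps$ to $2$ along a translate of $\chi|_{[0,L]}$, equals $2$ on an interval (its plateau), and returns to $\eps$ symmetrically. We place infinitely many bumps on $[1,\infty)$ one after the other, with gaps of length $1$, and assign them alternately to two functions $p,q:[0,\infty)\to[\eps,2]$. Each of $p,q$ equals $\eps$ outside its own bumps. In particular,
\begin{equation}\label{pq}
pq\le2\eps=\frac1{4N^2}.
\end{equation}
Consider the nonincreasing functions
$$
D(t)=\exp\int_0^t(p-2),\qquad E(t)=\exp\int_0^t(q-2).
$$
On a plateau of $p$, the function $D$ is constant, and its value is determined by the preceding choices. We take the inverse of this value as the length of the plateau. We do the same for $q$ and $E$. In this way,
\begin{equation}\label{div}
\int_0^\infty D=\int_0^\infty E=\infty .
\end{equation}
Define
$$
A(t)=\int_0^\infty e^{-(N-2)s}E(t+s)\,ds,\qquad B(t)=\int_0^\infty e^{-(N-2)s}D(t+s)\,ds .
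$$
Then $(N-2)A-A'=E$ and $(N-2)B-B'=D$. Since $e^{-2s}E(t)\le E(t+s)\le1$, and likewise for $D$,
\begin{equation}\label{AB}
E/N\le A\le1,\qquad D/N\le B\le1 .
\end{equation}
By \eqref{div} and \eqref{AB}, $U(t)=\int_0^tA$ and $V(t)=\int_0^tB$ are smooth diffeomorphisms of $[0,\infty)$, with $U,V\le t$. We may therefore define smooth positive functions $f,g$ on $[0,\infty)$ by
$$
f(U(t))=e^{2t}D(t),\qquad g(V(t))=e^{2t}E(t).
$$
They satisfy $f(0)=g(0)=1$ and
\begin{equation}\label{logder}
(\log f)'(U)=\frac pA>0,\qquad(\log g)'(V)=\frac qB>0 .
\end{equation}
Let us check that $p/A$ is nondecreasing. We have
$$
-A'(t)=\int_0^\infty\big(2-q(t+s)\big)e^{-(N-2)s}E(t+s)\,ds\ge0,
$$
so only the points where $p'(t)<0$ need attention. At such a point, $q=\eps\le1$ on $[t,t+1]$, and thus
$$
-A'(t)\ge\int_0^1e^{-(N-2)s}E(t+s)\,ds=A(t)-e^{-(N-2)}A(t+1)\ge\tfrac12A(t).
$$
Since $p'/p\ge-1/10$, we get $(p/A)'(t)>0$. Likewise, $q/B$ is nondecreasing. By \eqref{logder}, $\log f$ and $\log g$ are convex with positive derivative. In particular, \eqref{R} holds.

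By \eqref{lap}, the unbounded functions $\bar u(x)=U(t)$ and $\bar v(x)=V(t)$ solve \eqref{sys} with $\lambda=\mu=1$ away from the origin. Moreover,
\begin{equation}\label{bar}
\bar u,\bar v\le\log\frac1{|x|},\qquad f(\bar u),g(\bar v)\le\frac1{|x|^2}.
\end{equation}
The function $\bar u-Tg(\bar v)$ is harmonic in $\Omega\setminus\{0\}$, vanishes on $\partial\Omega$ and grows at most logarithmically at $0$. Hence $\bar u=Tg(\bar v)$, and similarly $\bar v=Tf(\bar u)$.

\step{Step 2. A strict supersolution of the linearized system.}
The following choice is modelled on the pairs of powers of $|x|$ used for the Lane--Emden system in \cite{cdg}. Let
$$
k=\frac{N-2}2,\qquad\theta=\log\frac ED+\frac12\log\frac qp,\qquad\bar\varphi=e^{kt+\theta/2},\qquad\bar\psi=e^{kt-\theta/2}.
$$
By \eqref{logder}, \eqref{AB} and \eqref{pq},
$$
g'(\bar v)=e^{2t}\,\frac{qE}B\le Ne^{2t}\,\frac{qE}D=N\sqrt{pq}\;e^{2t+\theta}\le\tfrac12e^{2t+\theta},
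$$
and similarly $f'(\bar u)\le\frac12e^{2t-\theta}$. We have $\theta'=q-p+\frac12(\log q-\log p)'$, and $p,q$ never vary at the same time. So $|\theta'|\le2+\frac1{20}$ and $|\theta''|\le\frac14$. The assumption $N\ge5$ means that $k\ge\frac32$, and therefore
$$
k^2-\frac{\theta'^2}4-\frac{|\theta''|}2\ge\frac94-\Big(\frac{41}{40}\Big)^2-\frac18>1 .
$$
By \eqref{lap}, $-\Delta\bar\varphi=e^{2t}(k^2-\theta'^2/4-\theta''/2)\,\bar\varphi\ge e^{2t}\bar\varphi$, and in the same way $-\Delta\bar\psi\ge e^{2t}\bar\psi$. Consequently,
\begin{equation}\label{strict}
-\Delta\bar\varphi\ge2g'(\bar v)\bar\psi,\qquad-\Delta\bar\psi\ge2f'(\bar u)\bar\varphi\qquad\text{in }\Omega\setminus\{0\}.
\end{equation}
Since $k-|\theta'|/2\ge1/3$, we also have
\begin{equation}\label{blow}
\bar\varphi,\bar\psi\ge c\,|x|^{-1/3}.
\end{equation}

\step{Step 3. Identification of the extremal solution.}
For the single equation, an unbounded stable energy solution is extremal, by a theorem of H.~Brezis and J.~L.~V\'azquez \cite{bv}. In our setting we argue directly. Let $\lambda=\mu=\kappa\in(0,1)$, and consider the increasing iteration
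$$
u^0=v^0=0,\qquad u^{j+1}=\kappa\,Tg(v^j),\qquad v^{j+1}=\kappa\,Tf(u^j).
$$
By induction, $u^j\le\kappa\bar u$ and $v^j\le\kappa\bar v$. Log-convexity, $g(0)=1$ and \eqref{bar} give $g(v^j)\le g(\bar v)^\kappa\le|x|^{-2\kappa}$, and the same bound holds for $f(u^j)$. Since $T(|x|^{-2\kappa})$ is bounded, the iteration converges to a classical solution. This is the minimal solution $(u_\kappa,v_\kappa)$. As $\kappa\uparrow1$, it increases to a pair $(u,v)$ with $0\le u\le\bar u$ and $0\le v\le\bar v$. By interior estimates, $(u,v)$ solves the equations with $\lambda=\mu=1$ classically in $\Omega\setminus\{0\}$.

Suppose that
$$
m:=\sup_{\Omega\setminus\{0\}}\max\Big\{\frac{\bar u-u}{\bar\varphi},\frac{\bar v-v}{\bar\psi}\Big\}>0 .
$$
By \eqref{bar} and \eqref{blow}, both quotients tend to zero at the origin and at $\partial\Omega$. So $m$ is attained at some $x_0\in\Omega\setminus\{0\}$, say by the first quotient. Then $m\bar\varphi-(\bar u-u)$ has a minimum at $x_0$. But convexity and \eqref{strict} give
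$$
-\Delta\big(m\bar\varphi-(\bar u-u)\big)\ge2m\,g'(\bar v)\bar\psi-g'(\bar v)(\bar v-v)\ge m\,g'(\bar v)\bar\psi>0,
$$
a contradiction. Hence $(u,v)=(\bar u,\bar v)$.

Finally, a classical solution with $\lambda=\mu\ge1$ would lie above all the pairs $(u_\kappa,v_\kappa)$, which is impossible since their limit is unbounded. Therefore $(1,1)\in\Upsilon$, and the corresponding extremal solution is $(\bar u,\bar v)$.
\qed

\end{document}
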